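# On the number of uniformly hyperbolic limit cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider planar polynomial differential systems
$$\dot x=P(x,y),\qquad \dot y=Q(x,y),$$
of arbitrary degree $n$. To each periodic orbit we assign the weight $\min\{1,|\chi|\}$, where $\chi$ is the logarithm of its multiplier. We prove that the total weight is at most $n^{C\log n}$, with $C$ an absolute constant. Hence, for $0<\delta\leqslant1$, at most $n^{C\log n}/\delta$ limit cycles have their multiplier outside $(e^{-\delta},e^{\delta})$. This gives an effective answer to Hilbert's 16th problem for uniformly hyperbolic limit cycles. Nothing is assumed about the coefficients, the singular points or the position of the cycles. We apply the results to Kolmogorov systems and to arbitrary smooth unfoldings of hyperbolic polycycles, including those whose return map is the identity.

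## 1. Introduction and main results

The starting point of this work is the study by Marín and Villadelprat [MV] of the polycycle that bounds the first quadrant in a Kolmogorov system
$$\dot x=xf(x,y),\qquad \dot y=yg(x,y).$$
They compute three coefficients of an asymptotic expansion of the displacement map and use them to bound the number of limit cycles that bifurcate from the polycycle. Their results were extended to other persistent polycycles in [QS].

Theorems of this kind are local instances of the second part of Hilbert's 16th problem, which asks for a bound on the number of limit cycles in terms of the degree alone. Smale [Sm] asked for a polynomial one. To reach any such bound by local analysis one has to treat all the limit periodic sets with all their degenerations, and the compactness argument that assembles the local results (see [Ro]) does not produce a number. Here we follow another route. We treat all the vector fields of a given degree at once, and we count each limit cycle according to how hyperbolic it is.

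**Definition 1.1.** Let $\gamma$ be a periodic orbit of a planar vector field $X$. Its *exponent* is
$$\chi(\gamma):=\oint_\gamma \operatorname{div}X\,dt,$$
so that $e^{\chi(\gamma)}$ is the derivative of the return map at $\gamma$. Given $\delta>0$, we say that $\gamma$ is *$\delta$-hyperbolic* if $|\chi(\gamma)|\geqslant\delta$.

Thus a $\delta$-hyperbolic orbit is a limit cycle that attracts or repels its neighbours by a definite factor at each turn. The notion is invariant under changes of coordinates and of time. Our main result is the following.

**Theorem A.** *There is an absolute constant $C$ such that the following assertions hold for every $n\geqslant2$ and every real planar polynomial vector field $X$ of degree at most $n$.*

*(a) The periodic orbits $\gamma$ of $X$ satisfy*
$$\sum_{\gamma}\min\{1,|\chi(\gamma)|\}\leqslant n^{C\log n}.$$

*(b) For each $\delta\in(0,1]$, the vector field $X$ has at most $n^{C\log n}/\delta$ limit cycles that are $\delta$-hyperbolic.*

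Some comments on the statement are in order. The constant $C$ is effectively computable. It comes from quantifier elimination in a fixed number of variables, and we have not tried to evaluate it. The truncation in (a) is necessary, because the exponent of the van der Pol cycle is an unbounded function of the parameter. The sum can be of order $n^2$, see Theorem 3.1.

The bound is uniform in the coefficients. It therefore applies to the $\delta$-hyperbolic cycles that bifurcate from any limit periodic set in any polynomial family, including polycycles with non-elementary vertices and slow-fast cycles. On the other hand, Theorem A does not bound the number of cycles whose multiplier is arbitrarily close to one, so it is not a bound for the Hilbert number $H(n)$. It shows that these almost neutral cycles are the only obstacle to an effective, quasi-polynomial bound.

Let us compare this with earlier work. The finiteness of the number of limit cycles of an individual polynomial vector field is the theorem of Écalle [Ec] and Ilyashenko [Il]. A proof that $H(n)<\infty$ has recently been announced in [OAI], but it is not effective. We use none of these results. In the opposite direction, Liu, Qin and Sun [LQS] obtained a lower bound for $H(n)$ with exponent larger than two, and Lundberg [Lu] one of order $n^4$.

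The explicit upper bounds that we know of are of two types. Some are perturbative, such as the double exponential bound for Abelian integrals in [BNY] and the bound $2^{25k^2}$ for elementary polycycles in generic $k$-parameter families in [Ka]. The others concern special classes and deteriorate as the vector field degenerates. The bound of Ilyashenko and Panov [IP] for Liénard equations depends on the size of the coefficients. The result closest in spirit to ours is that of Ilyashenko and Llibre [IL]. It deals with quadratic vector fields at a definite distance from the centers and from the fields with a line of singular points, and it counts the cycles that stay away from the singular points and from infinity. To the best of our knowledge, no effective bound for the number of $\delta$-hyperbolic cycles was available before, even for $\delta=1$.

The proof has two independent ingredients. Theorem 2.6 shows that, outside an algebraic curve of controlled degree, the orbits of $X$ carry an approximate transverse affine structure whose total curvature is bounded by a power of $n$. It follows that the return maps are compositions of exponentials, logarithms and maps of bounded distortion. Theorem 2.13 estimates the fixed points of any such composition. The factor $\log n$ in the exponent appears only in this second step, and we do not know whether it can be removed.

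Several of the tools are classical. The one-forms that we use are those of Godbillon and Vey [GV], and measuring distortion by the variation of the logarithm of the derivative goes back to Denjoy. The subdivision of the plane by nearest roots is in the spirit of the preparation theorem of Lion and Rolin [LR]. The cancellation of exponentials against logarithms is the theme of the work on Dulac's problem [Ec, Il]. The halving argument in Theorem 2.13 resembles Gusfield's bound for parametric shortest paths [Gu].

Section 2 contains the proof of Theorem A, preceded by the facts from semialgebraic geometry that it needs. Section 3 gives two applications. Theorem 3.1 concerns Kolmogorov systems of arbitrary degree. Theorem 3.2 concerns smooth unfoldings of hyperbolic polycycles, and its bound depends only on the number of saddles.

## 2. Proof of Theorem A

We fix $n\geqslant2$ and $X=P\partial_x+Q\partial_y$ of degree at most $n$. We assume that $P\not\equiv0$, since otherwise there are no periodic orbits.

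**Definition 2.1.** We write $A\lesssim B$ if $A\leqslant n^cB$ for an absolute constant $c$. By *few* objects we mean a number $\lesssim1$ of them. A semialgebraic subset of $\mathbb R^m$ is *simple* if it can be described by sign conditions on few real polynomials of degree $\lesssim1$. A function is *simple* if its graph is simple, and a one-form is *simple* if its coefficients are.

The dimension $m$ will always be bounded by an absolute constant. No condition is imposed on the size of the coefficients of the polynomials. The exponent $c$ may increase each time that the next result is applied. This is harmless because these applications are nested only a bounded number of times.

**Proposition 2.2.** *The following assertions hold.*

*(a) A set defined from few simple sets by a first order formula in a bounded number of variables is simple. In particular, the derivatives of a simple function are simple.*

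*(b) Given few simple sets and functions in $\mathbb R$ or $\mathbb R^2$, there is a cylindrical partition into few simple analytic cells such that each set is a union of cells and each function is analytic on every cell of its domain.*

*(c) A simple set with empty interior lies in the zero set of a nonzero polynomial of degree $\lesssim1$.*

*(d) If $g$ is a simple function of one variable then $\int|g'|\lesssim\sup|g|$, the integral and the supremum being taken over its domain.*

The first three assertions are the standard bounds for cylindrical algebraic decomposition in a fixed dimension, see [BPR, Chapters 5 and 11] and, for the analyticity, [BCR, Chapters 2 and 9]. Assertion (d) follows because $g$ has few intervals of monotonicity.

The next lemma is a quantitative form of the fact that a nonzero Puiseux exponent cannot be too small.

**Lemma 2.3.** *Let $u$ and $g$ be simple, analytic and nowhere zero on an interval. Then there exists $N$, with $2\leqslant N\lesssim1$, such that*
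$$\int_E|g'/g|\lesssim1,\quad\text{where } E:=\{N|g'/g|\leqslant|u'/u|\}.$$

**Proof.** The image of $(u,g)$ is simple and has empty interior. Hence there is a relation $\sum c_{ij}u^ig^j=0$ of degree $d\lesssim1$, with $p\geqslant 2$ nonzero terms. At each point the quotient of the two largest terms has modulus in $[1/p,p]$. The interval is thus covered by few simple sets on each of which some function $v=cu^ig^j$, with $(i,j)\in\mathbb Z^2\setminus\{0\}$ and $|j|\leqslant d$, satisfies $1/p\leqslant|v|\leqslant p$. On such a set $\int|v'/v|\lesssim1$ by Proposition 2.2(d). Take $N=2d$. Then, whether $i$ is zero or not, on $E$ we have $|v'/v|=|iu'/u+jg'/g|\geqslant|g'/g|$. ∎

**Lemma 2.4.** *Let $R\not\equiv0$ be a rational function with at most $D$ zeros and poles in $\mathbb C$, counted with multiplicities.*

*(a) If none of them lies in an open disc of radius $r$, then $|R'/R|\leqslant2D/r$ on the concentric closed disc of radius $r/2$.*

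*(b) Suppose that none of them lies in $r_-<|z|<r_+$, where $0\leqslant r_-<r_+\leqslant\infty$, and set $\varepsilon(z):=|z|/r_++r_-/|z|$. Then there is an integer $\kappa$, with $|\kappa|\leqslant D$, such that*
$$|zR'(z)/R(z)-\kappa|\leqslant2D\,\varepsilon(z)\quad\text{whenever }\varepsilon(z)\leqslant1/2.$$

*(c) Let $F$ be a real $\mathscr C^2$ function on $[w-1/M,w+1/M]$ with $F'\neq0$ and $|F''|\leqslant M|F'|$. If $0<|F(w)|<|F'(w)|/(3M)$, then $F$ has a unique zero $w_*$ in this interval, and $(F'(w)-F'(w_*))/F(w)$ is a value of $F''/F'$ on it.*

**Proof.** Assertions (a) and (b) follow by writing $R'/R=\sum\pm1/(z-z_j)$. In (b), $\kappa$ is the signed number of points $z_j$ with $|z_j|\leqslant r_-$. In (c) we have $|F'|\geqslant|F'(w)|/e$ on the whole interval, which gives the zero. The last claim is Cauchy's mean value theorem. ∎

**Definition 2.5.** Set $\omega:=P\,dy-Q\,dx$. A one-form $\alpha$ is *adapted* to $X$ if $d\omega=\alpha\wedge\omega$ or, equivalently, if $\alpha(X)=\operatorname{div}X$. We call $d\alpha$ its *curvature*.

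A closed adapted form amounts locally to an integrating factor, and in general there is no algebraic one. The first ingredient of the proof is that there is always a piecewise algebraic adapted form of small total curvature.

**Theorem 2.6.** *There exist a nonzero polynomial $W$ of degree $\lesssim1$ and a simple analytic adapted form $\alpha$ on $\{W\neq0\}$ such that*
$$\iint_{\{W\neq0\}}|d\alpha|\lesssim1.$$

**Proof.** Set $f=Q/P$. We use two kinds of adapted forms. The first one is
$$\alpha=d\log|P|+f_y\,dx,\quad\text{with}\quad|d\alpha|=|f_{yy}|\,dx\,dy.\tag{1}$$
For the second one, take coordinates $(x,w)$ in which the orbits satisfy $dw/dx=F(x,w)$, so that $\omega=Py_w(dw-F\,dx)$. Then for any function $c(x)$ the form
$$\alpha=d\log|Py_w|+c\,dx+b\,dw,\quad\text{where }b:=\frac{F_w-c}{F},\tag{2}$$
is adapted wherever $PF\neq0$, and $d\alpha=b_x\,dx\wedge dw$.

If $f_{yy}\equiv0$ then (1) proves the result. Otherwise we discard $\{P=0\}$ and the few vertical lines on which $f_{yy}$ vanishes identically. Set $D=6n$ and $L=100D$. For fixed $x$, each rational function to which we apply Lemma 2.4 has at most $D$ zeros and poles.

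We are going to attach to each point $(x,y)$ a bounded number of data, one after another. Ties are broken by taking the smallest value. Each datum is a simple function of $(x,y)$ that takes finitely many values for fixed $x$. After each choice, and after each distinction of cases, we subdivide by Proposition 2.2(b) and discard the cells with empty interior. Consequently we always work on one of few open cells
$$U=\{x\in I,\ y_-(x)<y<y_+(x)\}.$$
On $U$ the same case holds at every point, and the data already chosen are analytic and hence depend on $x$ only. By Proposition 2.2(c), it suffices to find on each final cell a simple analytic adapted form with $\iint_U|d\alpha|\lesssim1$.

Let $\theta_0$ be the number nearest to $y$ among $0$ and the real parts of the zeros and poles of $f_{yy}(x,\cdot)$. We may assume that $r_0:=|y-\theta_0|>0$. The function $f_{yy}(x,\cdot)$ has no zeros or poles in the complex disc $|\zeta-y|<r_0$. By Lemma 2.4(a),
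$$\left|\log\frac{f_{yy}(x,\zeta)}{f_{yy}(x,y)}\right|\leqslant\frac15\quad\text{for }|\zeta-y|\leqslant\frac{r_0}{10D}.\tag{3}$$

We now perform at most three rounds, indexed by $j=0,1,2$. Round $j$ begins with a function $\theta=\theta_j(x)$ such that $z=z_j:=y-\theta_j$ satisfies $0<|z|\leqslant r_0$. For fixed $x$ we consider the rational functions
$$G(z):=\frac{f(x,\theta+z)-\theta'}{z}\quad\text{and}\quad K(z):=zG_z(z).$$
Since $(zK)_z=zf_{yy}$, we have $K\not\equiv0$. The moduli of the nonzero zeros and poles of $K$ will be called *scales*. There are three cases.

*Case 1: no scale lies in $[|z|/L,L|z|]$.* Let $r_-$ be the largest scale below $|z|$ and $r_+$ the smallest one above it, with $r_-=0$ or $r_+=\infty$ if there is none. We apply Lemma 2.4(b) to $K$. On the ring $Lr_-\leqslant|\zeta|\leqslant r_+/L$, which contains $z$, we have $\varepsilon(\zeta)\leqslant2/L$ and
$$|\zeta K'(\zeta)/K(\zeta)-\kappa|\leqslant2D\varepsilon(\zeta)\leqslant1/25.\tag{4}$$
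We claim that $\kappa\neq0$. Indeed, if $\kappa=0$ then (4) shows that $K(\zeta)/K(z)$ has positive real part on the circle $|\zeta|=|z|$. This is impossible because $K=\zeta G_\zeta$ has mean zero on that circle.

Let $\rho$ be the scale $r_\pm$ that gives the larger summand in $\varepsilon(z)$, or $\rho=1$ if there are no scales. We use (2) with $w=\log|z/\rho|$. Then
$$F=G-\rho'/\rho,\qquad F_w=K\qquad\text{and}\qquad\varepsilon(z)\leqslant2e^{-|w|}.$$
Note that $dw$ and $y_w=z$ are simple, and so is each level curve of $w$. We discard $\{F=0\}$ and choose $c$ so that
$$|b-\kappa|\lesssim\varepsilon(z)^{1/2}.\tag{5}$$

Suppose first that $|F|<|F_w|/(6D)$. Within $w$-distance $1$ of our point, Lemma 2.4(b) gives $|F_{ww}/F_w-\kappa|\leqslant6D\varepsilon(z)\leqslant1$. Hence Lemma 2.4(c) applies with $M=2D$, and (5) holds with $c=F_w(x,w_*)$.

Suppose now that $|F|\geqslant|F_w|/(6D)$, and set $\psi=F_w-\kappa F$. We move along the real half-line that contains $z$, towards modulus $Lr_-$ if $\kappa>0$ and towards modulus $r_+/L$ if $\kappa<0$. At $w$-distance $t$ from the starting point, (4) gives
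$$|F_w|\leqslant|K(z)|e^{-3t/4}\quad\text{and}\quad|F_{ww}/F_w-\kappa|\leqslant\min\{1/25,\,2De^t\varepsilon(z)\}\leqslant(D\varepsilon(z))^{1/2}e^{t/2}.$$
Since $\psi_w=(F_{ww}/F_w-\kappa)F_w$, the function $\psi$ has a limit $c$ at the end of this segment, and at the starting point $|\psi-c|\leqslant4(D\varepsilon(z))^{1/2}|F_w|$. With this choice of $c$ we have $b-\kappa=(\psi-c)/F$, and (5) follows.

For each fixed $w$ the function $x\mapsto b(x,w)-\kappa$ on the corresponding slice of $U$ is simple, with bounds independent of $w$. By (5) and Proposition 2.2(d),
$$\iint_U|d\alpha|=\iint|b_x|\,dx\,dw\lesssim\int_{\mathbb R}e^{-|w|/2}\,dw=4.$$

In the other two cases there is a scale $\rho=\rho_j$ in $[|z|/L,L|z|]$. Let $\mathcal D$ be the complex disc $|\zeta-y|<|z|/(10D)$. It contains no pole of $f(x,\cdot)$.

*Case 2: $f_y(x,\cdot)-\rho'/\rho$ has no zero in $\mathcal D$.* We use (2) with $w=z/\rho$, so that $|w|\leqslant L$ and $F_w=f_y-\rho'/\rho$. Set $M=20D^2L$. By Lemma 2.4(a), $|F_{ww}|\leqslant M|F_w|$ within $w$-distance $1/M$ of our point. We discard $\{F=0\}$. If $|F|\geqslant|F_w|/(3M)$ we take $c=0$. Otherwise we take $c=F_w(x,w_*)$, with $w_*$ given by Lemma 2.4(c). Either way $|b|\leqslant3M$, and Proposition 2.2(d) gives $\iint|b_x|\,dx\,dw\lesssim1$.

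*Case 3: $f_y(x,\cdot)-\rho'/\rho$ has a zero in $\mathcal D$.* By (3), the function $f_{yy}(x,\cdot)/f_{yy}(x,y)$ has positive real part on the convex set $\mathcal D$. So $f_y(x,\cdot)$ is injective there. The zero is therefore unique, and hence real. We call it $\theta_{j+1}$. Thus
$$f_y(x,\theta_{j+1})=\rho_j'/\rho_j\quad\text{and}\quad|z_{j+1}|<|z_j|/(10D).\tag{6}$$
If $j<2$, we discard $\{z_{j+1}=0\}$ and pass to the next round.

It remains to treat a cell $U$ on which Case 3 occurs in all three rounds. There we use the form (1). Set $A=|f_{yy}(x,y)|$. For $j=1,2$, the relation (6) gives
$$\bigl(\log(\rho_j/\rho_{j-1})\bigr)'=f_y(x,\theta_{j+1})-f_y(x,\theta_j)\quad\text{and}\quad|z_j|/2\leqslant|\theta_{j+1}-\theta_j|\leqslant2|z_j|.$$
By (3), the modulus of this logarithmic derivative lies between $A\rho_j/(3L)$ and $3LA\rho_j$. Setting $u=\rho_1/\rho_0$ and $g=\rho_1/\rho_2$, we get
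$$A\rho_2\leqslant3L\,|g'/g|,\qquad|g'/g|\leqslant\frac{9L^2}{g}\,|u'/u|\qquad\text{and}\qquad g\geqslant L^{-2}.$$
The vertical sections of $U$ have length at most $2L\rho_2$. Hence
$$\iint_U|d\alpha|\leqslant6L^2\int_I|g'/g|.$$
Let $N$ be given by Lemma 2.3. That lemma shows that the integral over $\{g\geqslant9L^2N\}$ is $\lesssim1$. On the complement $L^{-2}\leqslant g\leqslant9L^2N$, and the same estimate follows from Proposition 2.2(d). ∎

We now turn to dimension one. From here on $\|\cdot\|$ denotes the $L^1$ norm on the interval under consideration.

**Definition 2.7.** A *connection* on an interval is a continuous function $a$. A *step* is a nowhere zero $\mathscr C^1$ function $d$. It has a *lower end* and an *upper end*, which are the connections
$$d^-:=d'/d\quad\text{and}\quad d^+:=d'/d+d.$$
A *path* from $a$ to $\hat a$ is a sequence of $k\geqslant0$ steps $d_i$, each one traversed from one of its ends, $p_i$, to the other one, $q_i$. Its *defect* is
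$$\|a-p_1\|+\|q_1-p_2\|+\dots+\|q_k-\hat a\|,$$
or $\|a-\hat a\|$ if $k=0$. The pull-backs by a smooth diffeomorphism $\varphi$ are
$$\varphi^*a=(a\circ\varphi)\varphi'+\varphi''/\varphi'\quad\text{and}\quad\varphi^*d=(d\circ\varphi)\varphi'.$$

One should think of a connection as $\tau''/\tau'$, where $\tau$ is a coordinate defined up to affine maps. If $\tau'=d$, then $d^-$ is the connection of $\tau$ and $d^+$ is that of $e^\tau$. So a step is an exponential or a logarithm, according to the direction in which it is traversed.

Pull-back preserves paths and their defects, also when $\varphi$ reverses the orientation. Paths can be reversed and concatenated, and the defect is subadditive under concatenation. Finally, the defect is the integral of a nonnegative function. Hence an interval on which it is at most $V$ can be cut into at most $1+V/\eta$ intervals on each of which it is at most $\eta$.

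An adapted form $\alpha$ *induces* on each transverse section $s\mapsto\sigma(s)$ the connection
$$\bigl(\log|\omega(\sigma')|\bigr)'-\alpha(\sigma').$$
This definition is compatible with pull-back under reparametrisations of the section.

**Lemma 2.8.** *Let $B$ be a closed flow box with transverse sides $\Sigma$ and $\hat\Sigma$, and let $\varphi\colon\Sigma\to\hat\Sigma$ be its transition map. If a smooth adapted form $\alpha$ on $B$ induces $a$ on $\Sigma$ and $\hat a$ on $\hat\Sigma$, then $\|\varphi^*\hat a-a\|\leqslant\iint_B|d\alpha|$.*

**Proof.** Take coordinates $(t,s)$ on $B$ in which the orbits are the lines $s=\text{constant}$ and the sides are $t=0$ and $t=1$. Write $\omega=m\,ds$ and $\alpha=\alpha_1dt+\alpha_2ds$. Since $\alpha$ is adapted, $\alpha_1=m_t/m$. The connection induced on $t=\text{constant}$ is $m_s/m-\alpha_2$. Its derivative with respect to $t$ is $\partial_s\alpha_1-\partial_t\alpha_2$, and the result follows by integration. ∎

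**Lemma 2.9.** *Let $a$ be a simple connection on a bounded interval. After removing few points, on each remaining interval there is a path from $a$ to $0$ with at most three steps and defect $\lesssim1$.*

**Proof.** By removing few points we may assume that each function below is analytic and either identically zero or nowhere zero. We may also assume that each comparison has the same outcome on the whole interval. Suppose that $a\neq0$ and set $a_1=a'/a$. Let $N$ be given by Lemma 2.3 for $(u,g)=(a,a_1)$, or $N=2$ if $a_1\equiv0$. We call a nowhere zero simple function $g$ *large* if $|g'|\leqslant g^2/N$.

*If $g$ is large, one step joins $g$ to $g'/g$ with defect $\lesssim1$.* Indeed, $v=1-g'/g^2$ takes values in $[1/2,3/2]$, so that $\|v'/v\|\lesssim1$. The step $d=gv$ has $d^+=g+v'/v$ and $d^-=g'/g+v'/v$.

*If $g$ is not large, at most two steps join $g$ to $0$ with defect $\lesssim1$.* In this case $|(1/g)'|>1/N$. Hence $|g|\leqslant N|\ell|$, where $\ell(t)=1/(t-t_0)$ and $t_0$ is one of the endpoints. Write $g=-\ell+v\ell$, with $|v|\leqslant N+1$. The step $\ell$ has $\ell^+=0$ and $\ell^-=-\ell$. It thus remains to join $-\ell$ to $g$, and we may assume that $v\neq0$. Let $N'$ be given by Lemma 2.3 for the pair $(t-t_0,v)$. If $N'|v'/v|>|\ell|$, then $\|v\ell\|\leqslant N'\|v'\|\lesssim1$ and no further step is needed. Otherwise $\|v'/v\|\lesssim1$ by that lemma, and we use the step $d=v\ell$, which has $d^-=-\ell+v'/v$ and $d^+=g+v'/v$.

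If $a$ is not large we are done. If it is large, one step takes us to $a_1$, and we are done unless $a_1$ is nonzero and large. In that case a second step takes us to $a_1'/a_1$. Since $N|a_1'/a_1|\leqslant|a_1|=|a'/a|$, Lemma 2.3 gives $\|a_1'/a_1\|\lesssim1$. ∎

Our next task is to bring an arbitrary path to a normal form.

**Definition 2.10.** A *ladder from $a$ down to $b$* is a path $d_1,\dots,d_m$ from $a$ to $b$, with $m\geqslant0$, in which every step is traversed from its upper end to its lower end and $|d_{j+1}|\leqslant|d_j|/16$ at every point.

For a ladder we have
$$a-b=d_1+\dots+d_m+e,\tag{7}$$
where $\|e\|$ is at most the defect. If $m\geqslant1$, then $\sum d_j$ has the sign of $d_1$ and $\sum|d_j|\leqslant2|d_1|$. In the next three results $J$ is a compact interval, $k\geqslant2$, and
$$\eta:=1/100,\qquad T:=2\log(100k).$$

**Lemma 2.11.** *Consider on $J$ two ladders from $a$ down to $b$ and to $\tilde b$, respectively. Suppose that each has at most $k$ steps and that their defects add up to at most $2\eta$. Then $J$ can be cut into at most $2k+1$ intervals with the following property. On each of them a final segment of one of the ladders, possibly empty, is a ladder from $\tilde b$ down to $b$ or from $b$ down to $\tilde b$, with defect at most $3T$.*

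**Proof.** Let the ladders be $d_1,\dots,d_m$ and $\tilde d_1,\dots,\tilde d_{\tilde m}$. We set $d_0^-=\tilde d_0^-=a$, $d_{m+1}^+=b$ and $\tilde d^+_{\tilde m+1}=\tilde b$. The functions
$$e_j:=(d_j^+-d_{j-1}^-)-(\tilde d_j^+-\tilde d_{j-1}^-),\qquad1\leqslant j\leqslant\min(m,\tilde m)+1,$$
satisfy $\sum\|e_j\|\leqslant2\eta$, where the norms are taken on $J$.

We construct intervals $J=J_0\supset J_1\supset\cdots$ such that, on $J_i$, the steps $d_i$ and $\tilde d_i$ have the same sign, $w_i:=\log(d_i/\tilde d_i)$ satisfies $|w_i|\leqslant1/2$, and
$$\Delta_i:=\int_{J_i}|d_i-\tilde d_i|\leqslant\frac\eta k+\|e_i\|+\frac12\Delta_{i-1}.\tag{8}$$
Here $w_0=0$ and $\Delta_0=0$. At each stage we set aside at most two intervals on which the conclusion of the lemma holds.

Suppose that $J_{j-1}$ has been constructed. Adding the inequalities (8) gives $\sum_{i<j}\Delta_i\leqslant6\eta$. On $J_{j-1}$ we have
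$$d_j^+-\tilde d_j^+=w_{j-1}'+e_j=\sum_{i\leqslant j}e_i-\sum_{i<j}(d_i-\tilde d_i),$$
and therefore
$$\int_{J_{j-1}}|d_j^+-\tilde d_j^+|\leqslant8\eta<1/10.\tag{9}$$
If $j=\min(m,\tilde m)+1$, then (9) gives the conclusion on $J_{j-1}$ and we stop.

Otherwise we call a subinterval of $J_{j-1}$ *settled* if the integral over it of $|d_j|$ or of $|\tilde d_j|$ is at most $T$. The conclusion holds on every settled interval. For instance, if $\|\tilde d_j\|\leqslant T$ there, then (7) and (9) give $\|\tilde b-d_j^+\|\leqslant2T+2\eta+1/10$. So $d_j,\dots,d_m$ is the required ladder from $\tilde b$ down to $b$.

Write $J_{j-1}=[s_0,s_3]$ and set
$$\nu=\exp\int_{s_0}^sd_j^+,\qquad\tilde\nu=\exp\int_{s_0}^s\tilde d_j^+,\qquad\xi=\nu/d_j,\qquad\tilde\xi=\tilde\nu/\tilde d_j.$$
Then $\xi'=\nu$ and $\tilde\xi'=\tilde\nu$, so that $d_j=\xi'/\xi$ and $\tilde d_j=\tilde\xi'/\tilde\xi$. Moreover $|\log(\nu/\tilde\nu)|\leqslant1/10$ by (9).

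Suppose that the two steps have opposite signs, say $d_j>0>\tilde d_j$. Cut $J_{j-1}$ into two parts on which $\nu$ has the same integral. On the right part the positive function $\xi$ grows by a factor of at most $2$. On the left part $|\tilde\xi|$ decreases by a factor of at most $1+e^{1/5}$. Both parts are settled and we stop.

Suppose now that the steps have the same sign. Reversing the orientation if necessary, we may assume that they are positive. Let $s_1$ be the first point at which $\int_{s_0}^sd_j$ and $\int_{s_0}^s\tilde d_j$ are both at least $2$. Define $s_2$ by $\int_{s_1}^{s_2}d_j=T$. If one of these points does not exist, then $J_{j-1}$ is the union of at most two settled intervals and we stop. Otherwise $[s_0,s_1]$ and $[s_1,s_2]$ are settled, and we set $J_j=[s_2,s_3]$.

For $s\geqslant s_1$, the quotients $(\xi-\xi(s_0))/\xi$ and $(\tilde\xi-\tilde\xi(s_0))/\tilde\xi$ lie in $[1-e^{-2},1]$. Their numerators agree up to a factor $e^{\pm1/10}$. Hence, on $[s_1,s_3]$,
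$$|w_j|=|\log(\nu/\tilde\nu)+\log(\tilde\xi/\xi)|\leqslant1/5+|\log(1-e^{-2})|<1/2.$$
On this interval we can thus write $d_j-\tilde d_j=qw_j$, with $q$ continuous and $d_j/2\leqslant q\leqslant2d_j$. For $j\geqslant2$ we have $q\leqslant|d_{j-1}|/8$ and $|d_{j-1}w_{j-1}|\leqslant2|d_{j-1}-\tilde d_{j-1}|$. Consequently
$$\int_{s_1}^{s_3}q|w_{j-1}|\leqslant\Delta_{j-1}/4,\tag{10}$$
and this is trivially true for $j=1$.

The difference $r=w_j-w_{j-1}$ satisfies $|r(s_1)|\leqslant1$ and
$$r'+qr=e_j-qw_{j-1}.$$
Write $r=r_0+r_1$, where $r_0$ solves the homogeneous equation with $r_0(s_1)=r(s_1)$. Then
$$\int_{s_2}^{s_3}q|r_0|\leqslant|r_0(s_2)|\leqslant e^{-T/2}=\eta/k.$$
Since $r_1(s_1)=0$ and $|r_1|'+q|r_1|\leqslant|e_j|+q|w_{j-1}|$ almost everywhere, (10) gives
$$\int_{s_1}^{s_3}q|r_1|\leqslant\|e_j\|+\Delta_{j-1}/4.$$
As $w_j=r_0+r_1+w_{j-1}$, these two estimates and (10) yield (8) for $i=j$. This completes the construction. ∎

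**Lemma 2.12.** *Consider on $J$ a ladder from $a$ down to $b$ and a ladder from $b$ down to $c$. Suppose that they have at most $k$ steps in all and that their defects add up to at most $2\eta$. Then $J$ can be cut into at most $2k+1$ intervals on each of which some of these steps form a ladder from $a$ down to $c$ with defect at most $3T$.*

**Proof.** Let the ladders be $d_1,\dots,d_m$ and $g_1,\dots,g_l$. We describe a step that only requires the total defect to be at most $1$, and then we iterate it. If $m=0$ or $l=0$ there is nothing to do. Otherwise
$$(\log|d_m/g_1|)'=g_1+(d_m^--g_1^+).$$
So $\log|d_m/g_1|$ differs by at most $1$ from a primitive $\Phi$ of $g_1$. Since $\Phi$ is monotone, each of the following conditions defines an interval.

- Where $\Phi\geqslant4$ we have $|g_1|\leqslant|d_m|/16$, and the concatenation is a ladder.
- Where $-T\leqslant\Phi\leqslant4$ we have $\|g_1\|\leqslant T+4$. We delete all the $g_i$ and obtain a ladder with defect at most $1+2(T+4)\leqslant3T$.
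- Where $\Phi\leqslant-T$ we have $\|d_m\|\leqslant\int e^{\Phi+1}|\Phi'|\leqslant e^{1-T}\leqslant1/(2k)$. We delete $d_m$, which adds at most $1/(2k)$ to the defect, and we repeat the step on this interval.

There are at most $k$ repetitions, so the total defect in the repeated step never exceeds $1$. ∎

We can now prove the second ingredient.

**Theorem 2.13.** *Let $h\colon J\to\mathbb R$ be smooth with $h'>0$. Suppose that there is a path from $0$ to $h''/h'$ with at most $k$ steps and defect $V$. Then, for an absolute constant $C_0$,*
$$\sum_{h(p)=p}\min\{1,|\log h'(p)|\}\leqslant(1+V)\,k^{C_0\log k}.$$

**Proof.** After cutting $J$ into at most $1+V/\eta$ intervals, we may assume that $V\leqslant\eta$. We divide the path into portions at ends of its steps. A portion is *reduced* on an interval if its two extreme connections admit there ladders down to a common connection, made of distinct steps of the portion and with total defect at most $\eta$.

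We look for numbers $N_i$ such that, for every portion with at most $2^i$ steps, $J$ can be cut into at most $N_i$ intervals on which the portion is reduced. A portion with at most one step is a ladder in one direction or the other, so $N_0=1$ will do.

Split a portion with at most $2^{i+1}$ steps into two halves, from $a$ to $a^*$ and from $a^*$ to $\hat a$. On each of at most $2N_i$ intervals both halves are reduced. There we have ladders from $a$ and $a^*$ down to some $b$, and from $a^*$ and $\hat a$ down to some $\tilde b$.

We apply Lemma 2.11 to the two ladders that start at $a^*$. On each resulting interval we may assume, by symmetry, that it provides a ladder from $b$ down to $\tilde b$. We cut again to make the defect of this ladder at most $\eta$. Lemma 2.12 then provides, on smaller intervals, a ladder from $a$ down to $\tilde b$. After one more subdivision, this ladder and the one from $\hat a$ have total defect at most $\eta$. We can therefore take
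$$N_{i+1}=2(2k+1)^2(2+3T/\eta)^2N_i\leqslant C_1k^3N_i,$$
with $C_1$ absolute. After $\lceil\log_2k\rceil$ iterations, the whole path is reduced on each of at most $k^{C_2\log k}$ intervals.

It suffices to estimate the sum over a finite set of fixed points. Take one of these intervals and shrink it to the convex hull of the chosen fixed points that it contains. It is then invariant under $h$. On it we have ladders from $0$ and from $h''/h'=h^*0$ down to a connection $b$. The pull-back of the first one is a ladder from $h^*0$ down to $h^*b$. Lemma 2.11 and (7) now give at most $2k+1$ subintervals on each of which
$$h^*b-b=S+e,$$
where $S$ has constant sign or is zero, and $\|e\|\leqslant3T$.

Let $p_1<\dots<p_m$ be the chosen fixed points in one of these subintervals. Set $\nu=\exp\int b$ and $u=\log\bigl((\nu\circ h)h'/\nu\bigr)$. Then $u'=S+e$ and $u(p_i)=\log h'(p_i)$. Since $h$ preserves $[p_i,p_{i+1}]$, the integral of $(\exp u-1)\nu$ over this interval is zero. Hence $u$ vanishes at some $t_i\in(p_i,p_{i+1})$.

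For $1<i<m$, the integral of $S+e$ over $[t_{i-1},t_i]$ is zero. As $S$ does not change sign, we get $\int|S|\leqslant\int|e|$ on that interval, and so
$$|\log h'(p_i)|\leqslant2\int_{t_{i-1}}^{t_i}|e|.$$
Each subinterval thus contributes at most $2+6T$ to the sum, and the result follows. ∎

**Proof of Theorem A.** Assertion (b) is a consequence of (a). To prove (a) it suffices to bound the sum over a finite set $\mathcal G$ of periodic orbits.

By a *nest* we mean a sequence $\gamma_1,\dots,\gamma_N$ in $\mathcal G$, each orbit surrounding the previous one, such that the closed annulus $\mathcal A$ between $\gamma_1$ and $\gamma_N$ contains no singular point. We claim that $\mathcal G$ is the union of few nests.

For $\gamma\in\mathcal G$, let $\Omega_\gamma$ be the region inside $\gamma$ and outside all the orbits of $\mathcal G$ that $\gamma$ surrounds. These regions are disjoint. The singular set has few connected components and avoids the periodic orbits, so few of the regions contain a singular point. If $\Omega_\gamma$ contains none, then it is an annulus because every periodic orbit has index one. Joining $\gamma$ to the inner boundary of $\Omega_\gamma$ in each such case proves the claim. It is thus enough to consider one nest, with $N\geqslant2$.

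Let $W$ and $\alpha$ be given by Theorem 2.6. Near $\{W=0\}$ we use instead the form
$$\alpha_0=\operatorname{div}X\;\frac{P\,dx+Q\,dy}{P^2+Q^2},$$
which is simple, adapted and analytic on $\mathcal A$. Since $\mathcal A$ is compact and $\{W=0\}$ has measure zero, we can choose $\sigma>0$ such that $W^2\not\equiv\sigma$ and
$$\iint_{\mathcal A\cap\{W^2\leqslant\sigma\}}|d\alpha_0|\leqslant1.$$
None of the bounds below depends on the value of $\sigma$.

Let $Z$ be the union of the curve $\{W^2=\sigma\}$ and a vertical line through a point inside $\gamma_1$. By Proposition 2.2, $Z$ splits into few points, called *vertices*, and few open analytic arcs, called *edges*. We can arrange that each edge is parametrised by $x$ or by $y$, that it ends at vertices or at infinity, and that $\omega$ vanishes along it either identically or nowhere. A vertex belongs to at most two of the closed annuli between consecutive orbits of the nest. Breaking the nest at these annuli gives few smaller nests. So we may assume that $\mathcal A$ contains no vertex.

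An edge along which $\omega$ vanishes cannot meet $\mathcal A$. Indeed, $\mathcal A$ is invariant and free of singular points, so it would contain the whole edge and its endpoints. A transverse edge crosses each periodic orbit at most once and has no end in $\mathcal A$. Hence, if it meets $\mathcal A$, it does so in a single arc from $\gamma_1$ to $\gamma_N$.

Thus $Z\cap\mathcal A$ consists of disjoint transverse arcs $\Sigma_0,\dots,\Sigma_{m-1}$, with $2\leqslant m\lesssim1$. We number them in the order in which $\gamma_1$ crosses them and set $\Sigma_m=\Sigma_0$. They cut $\mathcal A$ into closed rectangles $B_1,\dots,B_m$. The vector field enters $B_i$ through $\Sigma_{i-1}$, leaves it through $\Sigma_i$, and has no singular point in it. By the Poincaré–Bendixson theorem each $B_i$ is a flow box. In particular, the return map $h\colon\Sigma_0\to\Sigma_0$ is an increasing analytic diffeomorphism.

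The polynomial $W^2-\sigma$ has constant sign in the interior of $B_i$. We equip $B_i$ with $\alpha$ if this sign is positive, and with $\alpha_0$ otherwise. The chosen form is analytic on the closed box, and the total curvature of all the boxes is $\lesssim1$. The form induces simple connections on the two sides of the box. Lemma 2.9 joins each of them to the connection $0$ of the parameter of its side, and Lemma 2.8 compares them across the box.

We pull all these paths back to $\Sigma_0$ by the transition maps and concatenate them. After removing few points from $\Sigma_0$, we obtain on each remaining interval a path from $0$ to $h^*0=h''/h'$, with at most $6m$ steps and defect $\lesssim1$.

The orbits of the nest correspond to distinct fixed points $p$ of $h$, and $\chi=\log h'(p)$. Each removed point contributes at most $1$ to the sum. In each remaining interval we apply Theorem 2.13 to a compact subinterval containing the fixed points in question. There are few intervals and few nests, and $6m\lesssim1$. The total is therefore at most $n^{C\log n}$. ∎

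## 3. Applications

We first return to Kolmogorov systems. The upper bound below requires no hypothesis on the boundary of the first quadrant. The lower bound uses the replication idea of Christopher and Lloyd [CL] in its Chebyshev form, cf. [EKM].

**Theorem 3.1.** *Let $K(n,\delta)$ be the supremum of the number of $\delta$-hyperbolic limit cycles in the first quadrant of*
$$\dot x=xf(x,y),\qquad\dot y=yg(x,y),$$
*over all real polynomials $f$ and $g$ of degree at most $n$. Then, for $n\geqslant1$ and $0<\delta\leqslant1$,*
$$\lfloor n/4\rfloor^2\leqslant K(n,\delta)\leqslant\frac{(n+1)^{C\log(n+1)}}{\delta}.$$

**Proof.** The upper bound is Theorem A(b). For the lower bound, let $(Y_1,Y_2)$ be the cubic vector field given in polar coordinates by $\dot r=r(1-4r^2)$, $\dot\theta=1$. Its limit cycle $r=1/2$ has exponent $-4\pi$. Let $\tau$ be the Chebyshev polynomial of degree $m=\lfloor n/4\rfloor\geqslant1$. The vector field
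$$\tau'(y)\,Y_1\bigl(\tau(x),\tau(y)\bigr)\partial_x+\tau'(x)\,Y_2\bigl(\tau(x),\tau(y)\bigr)\partial_y$$
has degree at most $4m-1$. The map $(x,y)\mapsto(\tau(x),\tau(y))$ sends $m^2$ disjoint rectangles diffeomorphically onto $(-1,1)^2$, and on them it takes orbits to orbits. So the new vector field has $m^2$ limit cycles with $|\chi|=4\pi$. We translate them into the first quadrant and multiply the vector field by $xy$. This gives a Kolmogorov system with $f$ and $g$ of degree at most $4m$, and it does not alter the exponents. ∎

The second application is local and does not need algebraicity. In a $\mathscr C^\infty$ family, infinitely many limit cycles can bifurcate from a hyperbolic polycycle. Their total weight is nevertheless bounded in terms of the number of saddles.

**Theorem 3.2.** *Let $\{X_\mu\}$ be a $\mathscr C^\infty$ family of vector fields on $\mathbb R^2$ or $\mathbb S^2$. Let $\Gamma$ be a polycycle of $X_{\mu_0}$, with a return map on one side, whose vertices are $k$ distinct hyperbolic saddles. Then there is a neighbourhood $U$ of $\Gamma$ such that, for all $\mu$ close to $\mu_0$, the periodic orbits of $X_\mu$ contained in $U$ satisfy*
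$$\sum_{\gamma\subset U}\min\{1,|\chi(\gamma)|\}\leqslant2\,(2k)^{C_0\log(2k)}.$$

**Proof.** Near each saddle we take smooth coordinates, depending on $\mu$, in which
$$X_\mu=xA\,\partial_x+yB\,\partial_y\quad\text{with }A>0>B\text{ on }[0,1]^2.$$
Let $U$ be a thin annular neighbourhood of $\Gamma$. The periodic orbits in $U$ correspond to fixed points of a map $h$, which is the composition of the $k$ Dulac maps from $\{y=1\}$ to $\{x=1\}$ and of $k$ regular transitions, see [Ro, Chapter 5]. We restrict $h$ to the convex hull of finitely many of these fixed points. The orbits involved then stay in $U$.

Near a saddle the form
$$\alpha=\Bigl(\frac1x+\frac{A_x}{A}\Bigr)dx+\Bigl(\frac1y+\frac{B_y}{B}\Bigr)dy$$
is adapted, and its curvature is bounded uniformly in $\mu$. On each of the two sections it induces a connection $-1/s+O(1)$, where $s$ stands for $x$ or $y$. The step $1/s$ joins $-1/s$ to $0$. Moreover, each regular transition $\varphi$ satisfies $\varphi^*0=O(1)$.

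By Lemma 2.8 we obtain a path from $0$ to $h''/h'$ with $2k$ steps. Its defect is at most a constant, independent of $\mu\approx\mu_0$, times the sum of the area of $U$ and the lengths of the parts of the sections inside $U$. It is therefore at most $1$ if $U$ is thin enough, and Theorem 2.13 gives the result. ∎

For the Kolmogorov polycycle of [MV] we have $k=3$, and the bound is an absolute constant. It holds in every degree, for all hyperbolicity ratios, when the return map is the identity, and for perturbations that break the sides of the triangle.

**Remark 3.3.** Theorem 2.13 also applies directly to an increasing composition $h$ of $k$ translated power functions
$$x_i=a_i+c_ix_{i-1}^{r_i},\qquad x_{i-1}>0,\quad c_ir_i\neq0.$$
These maps govern the bifurcations of multi-layer canard cycles [DR] and underlie the construction in [LQS]. Regard each $x_i$ as a function of $x_0$ and set $d=x_{i-1}'/x_{i-1}$. The steps $d$ and $r_id$ have the same lower end, and their upper ends are $x_{i-1}''/x_{i-1}'$ and $x_i''/x_i'$. So there is a path from $0$ to $h''/h'$ with $2k$ steps and defect zero. Consequently, for $0<\delta\leqslant1$, the map $h$ has at most $(2k)^{C_0\log(2k)}/\delta$ fixed points with $|\log h'|\geqslant\delta$. By comparison, the theory of fewnomials [Kh] counts all the nondegenerate fixed points but gives a bound of the form $2^{O(k^2)}$.

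## References

[BCR] J. Bochnak, M. Coste and M.-F. Roy, *Real algebraic geometry*, Springer, 1998.

[BNY] G. Binyamini, D. Novikov and S. Yakovenko, On the number of zeros of Abelian integrals, *Invent. Math.* 181 (2010), 227–289.

[BPR] S. Basu, R. Pollack and M.-F. Roy, *Algorithms in real algebraic geometry*, 2nd ed., Springer, 2006.

[CL] C. J. Christopher and N. G. Lloyd, Polynomial systems: a lower bound for the Hilbert numbers, *Proc. Roy. Soc. London Ser. A* 450 (1995), 219–224.

[DR] F. Dumortier and R. Roussarie, Multi-layer canard cycles and translated power functions, *J. Differential Equations* 244 (2008), 1329–1358.

[Ec] J. Écalle, *Introduction aux fonctions analysables et preuve constructive de la conjecture de Dulac*, Hermann, 1992.

[EKM] O. Eshkobilov, S. Kadyrov and K. Mamayusupov, Limit-cycle replication via Chebyshev pullbacks and a quadratic ceiling for separable schemes, arXiv:2604.12883.

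[Gu] D. Gusfield, *Sensitivity analysis for combinatorial optimization*, Ph.D. thesis, University of California, Berkeley, 1980.

[GV] C. Godbillon and J. Vey, Un invariant des feuilletages de codimension 1, *C. R. Acad. Sci. Paris Sér. A* 273 (1971), 92–95.

[Il] Yu. Ilyashenko, *Finiteness theorems for limit cycles*, American Mathematical Society, 1991.

[IL] Yu. Ilyashenko and J. Llibre, A restricted version of Hilbert's 16th problem for quadratic vector fields, *Mosc. Math. J.* 10 (2010), 317–335.

[IP] Yu. Ilyashenko and A. Panov, Some upper estimates of the number of limit cycles of planar vector fields with applications to Liénard equations, *Mosc. Math. J.* 1 (2001), 583–599.

[Ka] V. Kaloshin, The existential Hilbert 16-th problem and an estimate for cyclicity of elementary polycycles, *Invent. Math.* 151 (2003), 451–512.

[Kh] A. Khovanskii, *Fewnomials*, American Mathematical Society, 1991.

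[LQS] J. Liu, C. Qin and X. Sun, A power lower bound for the Hilbert numbers of planar polynomial vector fields, arXiv:2611.37789.

[LR] J.-M. Lion and J.-P. Rolin, Théorème de préparation pour les fonctions logarithmico-exponentielles, *Ann. Inst. Fourier* 47 (1997), 859–884.

[Lu] E. Lundberg, A quartic lower bound for the Hilbert number, arXiv:2612.01169.

[MV] D. Marín and J. Villadelprat, On the cyclicity of Kolmogorov polycycles, arXiv:2203.12972.

[OAI] OpenAI, Uniform bounds for planar polynomial limit cycles, preprint, 2026, github.com/openai/math.

[QS] L. Queiroz Arakaki and P. Santana, On the cyclicity of persistent hyperbolic polycycles, arXiv:2504.07225.

[Ro] R. Roussarie, *Bifurcations of planar vector fields and Hilbert's sixteenth problem*, Birkhäuser, 1998.

[Sm] S. Smale, Mathematical problems for the next century, *Math. Intelligencer* 20 (1998), no. 2, 7–15.
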